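\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}[section]
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{An Exponential Lower Bound for Non-monotone Variational Inequality Problems with Uniform P-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the oracle complexity of box-constrained variational inequalities whose mapping is a Lipschitz P-function, the classical relaxation of strict monotonicity that keeps the solution unique. Let $n$ be the dimension and $b=\log_2(1/\eps)$. Nested bisection reaches residual $\eps$ with $(19n^2b)^n$ evaluations of the mapping. We prove that, for $b\ge10^4n^6$, every randomized algorithm needs at least $(b/(10^4n^6))^n$ evaluations. This holds even if the mapping is an infinitely differentiable uniform P-function and each evaluation returns all of its derivatives. The complexity is therefore $\Theta(\log^n(1/\eps))$ in every fixed dimension, and no oracle algorithm is polynomial in $n$ and $\log(1/\eps)$, in contrast with the monotone and Minty cases. The lower bound covers nonlinear complementarity problems as well. Finally, when the mapping is given by a program, we show that the problem is hard for the promise version of the class UEOPL, and hence hard under cryptographic assumptions. Both negative results rest on one linear change of variables, which turns positivity of the leading principal minors into positivity of all principal minors.
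\end{abstract}

\section{Introduction}\label{sec:intro}

Variational inequalities (VI) are a common language for optimization, complementarity and equilibrium problems. Monotone VI's can be solved efficiently and general ones cannot, so a basic question is which relaxations of monotonicity preserve tractability. This paper answers that question for one of the oldest such relaxations. Let $G:\RR^n\to\RR^n$ be continuous, and let $\Gamma$ be a product of closed intervals that contains $[0,1]^n$. We study the model
\[
\mbox{(VIP)}\qquad\mbox{Find $u^*\in\Gamma$ such that }\ \langle G(u^*),u-u^*\rangle\ge0,\quad\forall u\in\Gamma .
\]
The choice $\Gamma=\RR^n_+$ gives the nonlinear complementarity problem, and $\Gamma=\RR^n$ gives a system of equations. Our interest is in the case where $G$ is a {\it P-function}:
\[
\max_i\,(u_i-v_i)\bigl(G_i(u)-G_i(v)\bigr)>0,\quad\forall u\ne v .
\]
Strict monotonicity asks the same of the sum over $i$.

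Two lines of work lead beyond monotonicity. The first assumes that a Minty solution exists. Zhao, Zhu and Zhang~\cite{ZZZ}, whose paper is our starting point, showed that many generalized monotonicity conditions imply a primal-dual form of this assumption. Under it they obtained an $o(1/\sqrt k)$ rate for an augmented Lagrangian method, and a linear rate when an error bound also holds. Anagnostides {\it et al.}~\cite{AFSZ} later proved that Lipschitz VI's with a Minty solution can be solved in time polynomial in $n$ and $\log(1/\eps)$.

The second line goes back to Gale and Nikaido~\cite{GN} and to Mor\'e and Rheinboldt~\cite{MR}, and assumes the P-property. For a Lipschitz uniform P-function, (VIP) has a unique solution and a global error bound, and this class is a standard setting for the global convergence of Newton-type and smoothing methods; see Facchinei and Pang~\cite{FP}. Its complexity is much less understood. For affine $G$ one obtains the P-matrix linear complementarity problem, whose polynomial solvability is a long-standing question and which belongs to the class UEOPL of Fearnley {\it et al.}~\cite{FGMS}. For its combinatorial abstraction, unique sink orientations, Schurr and Szab\'o~\cite{SS} proved an almost quadratic query lower bound.

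Recent results might suggest that all P-functions are tractable. If $T$ is a contraction in some $\ell_p$-norm, then $I-T$ is a P-function, and polynomially many evaluations suffice to approximate its zero~\cite{CLY,HLSW}. Polynomial running time was obtained for even $p$ by Daskalakis, Farina and Zhang~\cite{DFZ}, and for $p=\infty$ through work of OpenAI, as explained by Fearnley~\cite{F}. For the related problem of Tarski fixed points, nested binary search is optimal in the plane~\cite{EPRY} but is already beaten in dimension three~\cite{FPS}. The exponential lower bound of Hirsch, Papadimitriou and Vavasis~\cite{HPV} concerns general Lipschitz maps and does not apply to P-functions. To our knowledge, no superpolynomial lower bound was known for this class.

We show that P-functions are intractable, and that nested bisection is essentially the best method for them. Writing $b=\log_2(1/\eps)$, we prove the following.
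\begin{description}
\item[(i)] One explicit linear change of variables turns every {\it cascade mapping}, a class that is easy to design with, into a uniform P-function (Theorem~\ref{thm:transfer}).
\item[(ii)] On the unit cube, nested bisection finds an $\eps$-solution with at most $(19n^2b)^n$ evaluations, even for $\mathrm P_0$-functions (Theorem~\ref{thm:upper}).
\item[(iii)] For $b\ge10^4n^6$, every randomized algorithm needs at least $(b/(10^4n^6))^n$ evaluations, even for smooth uniform P-functions and with access to all derivatives (Theorem~\ref{thm:lower}). This is our main result.
\item[(iv)] Access to the code of $G$ does not remove the difficulty: the problem is then hard for the promise version of UEOPL (Theorem~\ref{thm:white}).
\end{description}

Section~\ref{sec:pre} fixes the assumptions and the oracle model. Section~\ref{sec:cascade} develops the change of variables. Section~\ref{sec:upper} presents the bisection scheme, and Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:white} treats mappings given by programs. Appendix~\ref{app} contains small examples.

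\section{Preliminaries}\label{sec:pre}

We write $\|\cdot\|$ for the maximum norm and for the matrix norm it induces, $\one$ for the all-one vector, and $\Pi$ for the Euclidean projection onto $\Gamma$. This projection acts coordinatewise, so it is nonexpansive in $\|\cdot\|$. For $y\in\RR^n$ we put $y_{>i}=(y_{i+1},\dots,y_n)$. The submatrix of $M$ with rows $I$ and columns $J$ is $M_{IJ}$. We often use that a determinant is bounded in absolute value by the product of the $\ell_1$-norms of its rows.

\subsection{P-functions}

\begin{definition}[P-properties of the mapping $G$]
The mapping $G$ is a {\it $\mathrm P_0$-function} if for all $u\ne v$ there is an index $i$ with $u_i\neq v_i$ and $(u_i-v_i)(G_i(u)-G_i(v))\ge0$. It is a {\it uniform P-function with modulus $\mu>0$} if
\[
\max_i\,(u_i-v_i)\bigl(G_i(u)-G_i(v)\bigr)\ge\mu\|u-v\|^2,\quad\forall u,v\in\RR^n .
\]
\end{definition}

Fix an accuracy $0<\eps\le1/2$, and let $b=\log_2(1/\eps)$.

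\begin{assumption} We refer to the following conditions.

\noindent(H$_1$) $\|G(u)-G(v)\|\le\|u-v\|$ for all $u,v$.

\noindent(H$_2$) $G$ is a $\mathrm P_0$-function.

\noindent(H$_3$) $G$ is a uniform P-function with modulus $\eps$, and it has a zero in $[0,1]^n$.
\end{assumption}

Condition (H$_1$) normalizes the Lipschitz constant. The upper bound needs only (H$_1$) and (H$_2$). All our hard instances satisfy (H$_1$) and the stronger condition (H$_3$).

\subsection{The accuracy measure and the oracle model}

\begin{definition}[$\eps$-solution]
The natural residual of (VIP) is $r(u)=\|u-\Pi(u-G(u))\|$. A point $u\in\Gamma$ is an {\it $\eps$-solution} if $r(u)\le\eps$.
\end{definition}

For $u\in\Gamma$ one has $r(u)\le\dist(0,G(u)+\mathcal N_\Gamma(u))$, where $\mathcal N_\Gamma$ is the normal cone, and $r(u)^2\le\sup_{v\in\Gamma}\langle G(u),u-v\rangle$. Lower bounds for $r$ therefore carry over to the KKT measure of~\cite{ZZZ} and to the gap used in~\cite{AFSZ}.

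An {\it algorithm with $Q$ queries} chooses at most $Q$ points of $\RR^n$, adaptively and possibly at random, and then outputs a point of $\Gamma$. Its computation between queries is unrestricted. In Section~\ref{sec:upper} a query at $u$ returns $G(u)$. In Section~\ref{sec:lower} it also returns the partial derivatives of $G$ at $u$ of all orders.

The following estimate is standard (cf.~\cite{FP}); we need its constant.

\begin{proposition}[Global error bound]\label{prop:eb}
Let $G$ satisfy {\rm(H$_1$)} and be a uniform P-function with modulus $\mu$. If $G(u^*)=0$ with $u^*\in\Gamma$, then $\|G(u)\|\le\|u-u^*\|\le2r(u)/\mu$ for all $u$.
\end{proposition}

\begin{proof}
The first inequality is (H$_1$). Put $d=u-u^*$ and $e=u-\Pi(u-G(u))$. The projection inequality in coordinate $i$ reads $(G_i(u)-e_i)(d_i-e_i)\le0$. Hence $d_iG_i(u)\le e_i(G_i(u)+d_i)\le2r(u)\|d\|$. Taking the maximum over $i$ gives $\mu\|d\|^2\le2r(u)\|d\|$.
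\end{proof}

\section{A Sufficient Condition for the Uniform P-Property}\label{sec:cascade}

It is hard to hide information in a P-function, because each of the $2^n$ principal subsystems must be well behaved. We now show that it is enough to control the $n$ leading subsystems.

\subsection{Cascade mappings}

Given $h_1,\dots,h_n:\RR^n\to\RR$, define $H:\RR^n\to\RR^n$ by overwriting the coordinates one at a time:
\begin{equation}\label{eq:cascade}
H_i(y)=h_i\bigl(H_1(y),\dots,H_{i-1}(y),\,y_i,\dots,y_n\bigr),\quad i=1,\dots,n .
\end{equation}
This is the pattern of a Feistel network in cryptography. Suppose that each $h_i$ is continuous and that $h_i(z)-z_i$ is nondecreasing in $z_i$. Then $H$ has exactly one zero $y^*$, which is obtained by solving $h_i(0,\dots,0,y_i,\dots,y_n)=0$ for $i=n,\dots,1$.

\begin{definition}[$K$-cascade]
Let $K\ge2n$ be an integer. The mapping~\eqref{eq:cascade} is a {\it $K$-cascade} if each $h_i$ is $K$-Lipschitz in each argument separately, $h_i(z)-z_i$ is nondecreasing in $z_i$, and $\|y^*\|\le K$.
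\end{definition}

\begin{lemma}[Secant matrices of a cascade]\label{lem:secant}
Let $H$ be a $K$-cascade and $y,y'\in\RR^n$. Then $H(y)-H(y')=B(y-y')$ for a matrix $B$ such that
\begin{equation}\label{eq:B}
|B_{ij}|\le K^{2n}\ \mbox{ for all $i,j$, and every leading principal minor of $B$ is at least $1$.}
\end{equation}
\end{lemma}

\begin{proof}
Put $\Delta y=y-y'$ and $\Delta H=H(y)-H(y')$. Changing the arguments of $h_i$ one at a time gives
\[
\Delta H_i=\sum_{j<i}c_{ij}\Delta H_j+\sum_{j\ge i}c_{ij}\Delta y_j,\qquad|c_{ij}|\le K,\quad c_{ii}\ge1,
\]
where we choose $c_{ij}=1$ if the corresponding increment is zero. Split $(c_{ij})$ into its strictly lower triangular part $C_L$ and its upper triangular part $C_U$, and let $B=(I-C_L)^{-1}C_U$. This is a unit lower triangular matrix times an upper triangular one, so its leading minor of order $q$ is $c_{11}\cdots c_{qq}\ge1$. From $B=C_U+C_LB$ and induction on $i$, the entries of row $i$ are bounded by $K(1+K)^{i-1}\le K^{2n}$.
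\end{proof}

\subsection{From leading minors to all principal minors}

Positivity of the leading minors was proposed as a univalence condition by Samuelson~\cite{S}, and it is much weaker than the P-property; see~\cite{GN} and Example~\ref{ex:cascade}. To close the gap we use a Vandermonde matrix with widely separated row scales:
\begin{equation}\label{eq:A}
R=K^{8n^2},\qquad V_{ki}=i^{\,k-1},\qquad A_{ki}=R^{\,n-k}V_{ki},\qquad1\le k,i\le n .
\end{equation}
Separating scales so that leading minors dominate is an old device, found for instance in the stabilization theorem of Fisher and Fuller~\cite{FF}. The Vandermonde factor makes the coordinates interchangeable. Under $y=Au$, {\it any} $q$ coordinates of $u$ span a subspace close to that of the {\it first} $q$ coordinates of $y$.

\begin{lemma}[Principal minors after the change of variables]\label{lem:minors}
If $B$ satisfies~\eqref{eq:B}, then every principal minor of $M=A^\top BA$ is at least $1/2$, and $\|M\|\le R^{2n}$. Moreover, $\|A^{-1}\|$ and $\|A^{-\top}\|$ are at most $nK^{n^2}$.
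\end{lemma}

\begin{proof}
The minors of $V$ are bounded in absolute value by $n^{n^2}\le K^{n^2}$, and those of $B$ by $(nK^{2n})^n\le K^{3n^2}$. Fix an index set $S$ of size $q\ge1$, and put $w(I)=\sum_{k\in I}(n-k)$. By the Cauchy--Binet formula,
\[
\det M_{SS}=\sum_{|I|=|J|=q}R^{\,w(I)+w(J)}\,\det V_{IS}\,\det B_{IJ}\,\det V_{JS}.
\]
Among sets of size $q$, the integer $w(I)$ attains its maximum $w_0$ only at $I_0=\{1,\dots,q\}$. The number $\det V_{I_0S}$ is a Vandermonde determinant with increasing integer nodes, so it is at least $1$. Hence the term $I=J=I_0$ is at least $R^{2w_0}$. There are fewer than $4^n\le K^{2n^2}$ other terms, each of absolute value at most $R^{2w_0-1}K^{5n^2}$. Therefore
\[
\det M_{SS}\ge R^{2w_0}\bigl(1-K^{7n^2}/R\bigr)\ge1/2 .
\]
The entries of $A$ are at most $R^{n-1}$, so $\|M\|\le n^3K^{2n}R^{2n-2}\le R^{2n}$. Finally, $\det V\ge1$ and Cramer's rule bound the entries of $V^{-1}$, and hence those of $A^{-1}$, by $K^{n^2}$.
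\end{proof}

\begin{lemma}[Modulus of a P-matrix]\label{lem:modulus}
Suppose that all principal minors of $M$ are at least $1/2$, and $\|M\|\le\Lambda$ with $\Lambda\ge1$. Then
$\max_id_i(Md)_i\ge(2n\Lambda^{n-1})^{-2}\|d\|^2$ for all $d$.
\end{lemma}

\begin{proof}
Let $\|d\|=1$ and $\gamma=\max\{0,\max_id_i(Md)_i\}$. For each $i$ there is $D_i\in[0,1]$ with
\[
|(1-D_i)d_i+D_i(Md)_i|\le\sqrt\gamma .
\]
Indeed, if $d_i(Md)_i\le0$ the combination can be made zero, and otherwise we take the number of smaller absolute value. Let $D=\operatorname{diag}(D_i)$ and $E=I-D+DM$. By multilinearity in the rows, $\det E$ is a convex combination of $1$ and the principal minors of $M$, so $\det E\ge1/2$. The cofactors of $E$ are bounded by $\Lambda^{n-1}$. Thus $1\le\|E^{-1}\|\,\|Ed\|\le2n\Lambda^{n-1}\sqrt\gamma$.
\end{proof}

\begin{theorem}[Cascades become uniform P-functions]\label{thm:transfer}
Let $H$ be a $K$-cascade and $\eps\le K^{-64n^4}$. With $R$ and $A$ as in~\eqref{eq:A}, define
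\begin{equation}\label{eq:G}
y(u)=RA\bigl(u-\tfrac12\one\bigr),\qquad G(u)=R^{-2n-1}A^\top H\bigl(y(u)\bigr).
\end{equation}
Then $G$ satisfies {\rm(H$_1$)} and {\rm(H$_3$)}, and every $\eps$-solution $u$ of {\rm(VIP)} satisfies $\|H(y(u))\|\le1$.
\end{theorem}

\begin{proof}
Put $\Lambda=R^{2n}$, and note that $\eps\le R^{-8n^2}$. For any $u,v$, Lemma~\ref{lem:secant} gives $G(u)-G(v)=\Lambda^{-1}A^\top BA(u-v)$ with $B$ as in~\eqref{eq:B}. Lemma~\ref{lem:minors} then gives (H$_1$). By Lemma~\ref{lem:modulus} and $4n^2\le\Lambda$, the mapping $G$ is a uniform P-function with modulus $\mu=\Lambda^{-2n}=R^{-4n^2}\ge\eps$. Its zero $u^*=\frac12\one+R^{-1}A^{-1}y^*$ lies in $[0,1]^n$, because $nK^{n^2+1}/R\le1/2$. This proves (H$_3$). If $r(u)\le\eps$, then Proposition~\ref{prop:eb} and $2nK^{n^2}\le R$ yield
\[
\|H(y(u))\|\le R^{2n+1}\|A^{-\top}\|\cdot\frac{2\eps}{\mu}\le R^{4n^2+2n+2}\eps\le1 . \qedhere
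\]
\end{proof}

The matrix $A$ depends only on $n$ and $K$. A query to $G$ therefore reveals exactly as much as a query to $H$.

\section{Nested Bisection Approach to Variational Inequality Problems}\label{sec:upper}

In this section $\Gamma=[0,1]^n$. Recursive bisection is a known technique for contractions~\cite{ShS,FGMS}. We analyze it for $\mathrm P_0$-functions in order to have a benchmark for the lower bound.

\subsection{The scheme}

Let $F(u)=G(u)+\frac\eps2u$ and $T=\lceil18n^2b\rceil$. The following procedure treats the first $k$ coordinates, while the others are held fixed. The algorithm is the call $\mathrm{NB}(n,\emptyset)$.

\noindent\rule{\textwidth}{1.2pt}

\noindent{\bf Procedure $\mathrm{NB}(k,u_{>k})$ (Nested Bisection)}

\noindent\rule[0.4\baselineskip]{\textwidth}{0.4pt}

\noindent If $k=0$, evaluate $F(u)$ and return $(u,F(u))$. Otherwise set $I=[0,1]$ and repeat $T$ times:
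\begin{enumerate}
\item Let $t$ be the midpoint of $I$, and compute $(v,F(v))=\mathrm{NB}\bigl(k-1,(t,u_{>k})\bigr)$.
\item If $F_k(v)>0$, replace $I$ by its left half. Otherwise replace $I$ by its right half.
\end{enumerate}
Return the last pair $(v,F(v))$.

\noindent\rule[0.25\baselineskip]{\textwidth}{0.4pt}

\subsection{Complexity analysis}

\begin{lemma}[Regularization]\label{lem:reg}
Under {\rm(H$_1$)} and {\rm(H$_2$)}, $F$ is a $2$-Lipschitz uniform P-function with modulus $\mu=(\eps/4)^{2n-1}$.
\end{lemma}

\begin{proof}
The Lipschitz bound is clear. Let $d=u-v\ne0$ and $\rho_j=(\eps/4)^j\|d\|$. At most $n-1$ of the numbers $|d_i|$ are below $\rho_0$. Hence one of the intervals $[\rho_{j+1},\rho_j)$, $0\le j<n$, contains none of them; put $\rho=\rho_j$. Let $v'_i=v_i$ if $|d_i|\ge\rho$, and $v_i'=u_i$ otherwise. Then $\|v-v'\|\le\eps\rho/4$. Applying (H$_2$) to $u$ and $v'$ gives an index $i$ with $|d_i|\ge\rho$ and $d_i(G_i(u)-G_i(v'))\ge0$. By (H$_1$),
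\[
d_i\bigl(F_i(u)-F_i(v)\bigr)\ge\tfrac\eps2d_i^2-\tfrac\eps4\rho|d_i|\ge\tfrac\eps4\rho^2\ge\mu\|d\|^2 . \qedhere
\]
\end{proof}

\begin{theorem}[Upper bound]\label{thm:upper}
Under {\rm(H$_1$)} and {\rm(H$_2$)}, nested bisection returns an $\eps$-solution of {\rm(VIP)} on $[0,1]^n$ after $T^n\le(19n^2b)^n$ evaluations of $G$.
\end{theorem}

\begin{proof}
The number of evaluations is $T^n$ by construction. Put $\kappa=2/\mu\le(4/\eps)^{2n}$. For fixed $u_{>k}$, the VI of $F$ on the corresponding slice of the cube has a solution $w^k(u_{>k})\in[0,1]^n$, which is unique by Lemma~\ref{lem:reg}. We show by induction that $\mathrm{NB}(k,u_{>k})$ returns a point within $\delta_k=(3\kappa^2)^k2^{-T}$ of it. The case $k=0$ is trivial.

For $k\ge1$, put $w(t)=w^{k-1}(t,u_{>k})$ and $\varphi(t)=F_k(w(t))$. For $t\ne t'$ and $i\ne k$, the product $(w_i(t)-w_i(t'))(F_i(w(t))-F_i(w(t')))$ is nonpositive. This follows from the two slice VI's if $i<k$, and the first factor vanishes if $i>k$. Hence
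\begin{equation}\label{eq:slice}
\mu\|w(t)-w(t')\|^2\le(t-t')\bigl(\varphi(t)-\varphi(t')\bigr)\le2|t-t'|\,\|w(t)-w(t')\| .
\end{equation}
In particular $w$ is $\kappa$-Lipschitz. Write $w^k(u_{>k})=w(t^*)$. Since $(t-t^*)\varphi(t^*)\ge0$, inequality~\eqref{eq:slice} gives $(t-t^*)\varphi(t)\ge\mu(t-t^*)^2$ for $t\in[0,1]$.

By the induction hypothesis, $|F_k(v)-\varphi(t)|\le2\delta_{k-1}$ in Step~2. A wrong half can therefore be chosen only if $|t-t^*|\le\kappa\delta_{k-1}$, so $t^*$ always stays within $\kappa\delta_{k-1}$ of $I$. The last midpoint satisfies $|t-t^*|\le2^{-T}+\kappa\delta_{k-1}$, and the returned point has error at most $\delta_{k-1}+\kappa(2^{-T}+\kappa\delta_{k-1})\le\delta_k$.

Finally, $\log_2(3\kappa^2)\le14nb$, so $\delta_n\le2^{-4n^2b}\le\eps/8$. The natural residual of $F$ is $4$-Lipschitz and vanishes at $w^n$. On the cube it differs from that of $G$ by at most $\eps/2$. Hence the output has $r\le4\delta_n+\eps/2\le\eps$.
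\end{proof}

\section{Lower Complexity Bound for Randomized Algorithms}\label{sec:lower}

We build a cascade in which solving equation $i$ is a binary search. Equation $i$ answers a comparison only when equations $1,\dots,i-1$ are nearly solved. Moving far enough to ask a new comparison replaces those earlier searches by independent ones, so the costs of the $n$ searches multiply. For two levels this is the mechanism of the planar Tarski bound in~\cite{EPRY}. Theorem~\ref{thm:transfer} allows us to use it on all $n$ levels.

\subsection{A random cascade}

Let $N=3^\nu\ge17n^2$ with $\nu$ an integer, and put $m_i=N^{2(n-i)}$. Fix a nondecreasing $C^\infty$ function $s:\RR\to[0,1]$ with $s=0$ on $(-\infty,0]$, $s=1$ on $[1,\infty)$ and $s'\le2$. Let
\[
\beta(t)=s\bigl(4n\dist(t,\ZZ)-1\bigr).
\]
This function is smooth and $8n$-Lipschitz. It equals $0$ if $\dist(t,\ZZ)\le\frac1{4n}$, and $1$ if $\dist(t,\ZZ)\ge\frac1{2n}$.

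At level $i$ we cover the space of the variables $y_{>i}$ by $n$ shifted grids of mesh $1/m_i$, a standard covering from dimension theory. For $k=1,\dots,n$ define
\[
c_{ik}(y)=\bigl\lfloor m_iy_{>i}+\tfrac kn\one\bigr\rfloor\in\ZZ^{n-i},\qquad
t_{ik}(y)=y_i+2N\Bigl(1-\prod_{j>i}\beta\bigl(m_iy_j+\tfrac kn\bigr)\Bigr).
\]
Empty products equal $1$, and for $i=n$ each grid has one cell. We call grid $k$ {\it active} at $y$ on level $i$ if $\dist(m_iy_j+\frac kn,\ZZ)\ge\frac1{4n}$ for all $j>i$. We always have $t_{ik}(y)\ge y_i$, and two further facts hold.
\begin{itemize}
\item[(a)] If $k$ is active, then $c_{ik}$ is constant near $y$. Otherwise $t_{ik}=y_i+2N$ in a neighborhood of $y$.
\item[(b)] For every $y$ and $i$ there is $k$ with $t_{ik}(y)=y_i$. Indeed, each $j>i$ satisfies $\dist(m_iy_j+\frac kn,\ZZ)<\frac1{2n}$ for at most one $k$, and there are fewer than $n$ such $j$.
\end{itemize}

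To every level $i$, grid $k$ and cell $c\in\ZZ^{n-i}$ we attach a {\it secret} $\xi(i,k,c)$. The secrets are independent and uniform on $\{N+1,\dots,2N\}$. Define
\begin{align}
\Psi_i(z)&=\prod_{k=1}^ns\bigl(t_{ik}(z)-\xi(i,k,c_{ik}(z))\bigr),\qquad
\omega_i(z)=\prod_{j<i}s\bigl(n+2-i-|z_j|\bigr),\nonumber\\
h_i(z)&=z_i+4N\,\omega_i(z)\bigl(2\Psi_i(z)-1\bigr).\label{eq:h}
\end{align}
The function $\Psi_i$ depends only on $z_i,\dots,z_n$, and $\omega_i$ only on $z_1,\dots,z_{i-1}$. The resulting mapping~\eqref{eq:cascade} is thus
\[
H_i(y)=y_i+4N\,\omega_i(H(y))\bigl(2\Psi_i(y)-1\bigr).
\]

\begin{definition}[Reaching a level]
For $1\le i\le n+1$, a point $y$ {\it reaches level $i$} if $|H_j(y)|\le n+2-i$ for all $j<i$.
\end{definition}

Every point reaches level $1$, and reaching level $n+1$ means that $\|H(y)\|\le1$. If $y$ reaches level $i+1$, then it reaches level $i$ and $\omega_i(H(y))=1$.

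\begin{lemma}[Passing a level locates a secret]\label{lem:hit}
If $y$ reaches level $i+1$, then $N+1<y_i<2N+1$, and some grid $k$ that is active at $y$ on level $i$ satisfies $\xi(i,k,c_{ik}(y))=\lfloor t_{ik}(y)\rfloor$.
\end{lemma}

\begin{proof}
We have $|y_i+4N(2\Psi_i(y)-1)|\le n$. If $\Psi_i(y)>0$, then $y_i>N+1$ by (b). If $\Psi_i(y)<1$, then $y_i\le t_{ik}(y)<2N+1$ for some $k$. So $\Psi_i(y)=1$ would give $H_i(y)>5N$, and $\Psi_i(y)=0$ would give $H_i(y)<1-2N$. Both are impossible. Hence $0<\Psi_i(y)<1$, both bounds on $y_i$ hold, and some factor of $\Psi_i(y)$ lies in $(0,1)$. Its grid is active, since by (a) inactive factors equal $1$ when $y_i>1$. Its argument lies in $(0,1)$, which identifies the secret.
\end{proof}

\begin{lemma}[Admissibility]\label{lem:adm}
For every choice of the secrets, $H$ is a $C^\infty$ $K$-cascade with $K=N^{4n}$.
\end{lemma}

\begin{proof}
On $\{z_i<N+1\}$ the function $\Psi_i$ vanishes, by (b). On $\{z_i>1\}$ each of its factors is smooth by (a): near any point, either its secret is constant or the factor is identically $1$. These two open sets cover $\RR^n$, so $\Psi_i$ is smooth. Each factor of $\omega_i$ is constant near $z_j=0$, so $\omega_i$ is smooth too.

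The function $h_i(z)-z_i$ is nondecreasing in $z_i$, because the factors of $\Psi_i$ are nonnegative and nondecreasing in $z_i$. For $j>i$ we have
\begin{equation}\label{eq:tlip}
|\partial t_{ik}/\partial z_j|\le16nNm_i .
\end{equation}
Thus $|\partial h_i/\partial z_j|$ is at most $8N$ for $j<i$, at most $1+16nN$ for $j=i$, and at most $256n^2N^2m_i$ for $j>i$. All three bounds are at most $N^{2n+2}\le K$. The zero of $H$ reaches every level, so its norm is at most $2N+1\le K$ by Lemma~\ref{lem:hit}.
\end{proof}

\subsection{A potential function and its analysis}

A {\it test} consists of a secret $\xi$ and an integer $q$. Its answer is one of $\xi<q$, $\xi=q$ and $\xi>q$. A secret is {\it found} once a test on it has been answered with equality. To a query at $y$ we assign the following tests:
\begin{quote}
For each level $i\le n$ that $y$ reaches, in increasing order, and each grid $k$ active at $y$ on that level, compare $\xi(i,k,c_{ik}(y))$ with $\lfloor t_{ik}(y)\rfloor$ and with $\lfloor t_{ik}(y)\rfloor-1$.
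\end{quote}

\begin{lemma}[Simulation of the oracle]\label{lem:sim}
Each of these tests is determined by $y$ and the answers to the earlier ones. Their answers determine $H(y)$ and all derivatives of $H$ at $y$.
\end{lemma}

\begin{proof}
We show by induction on $i$ that the answers up to level $i$ determine the germ of $H_i$ at $y$. The values $H_j(y)$, $j<i$, tell us whether $y$ reaches level $i$. If it does not, then $\omega_i\circ H$ vanishes near $y$, and there $H_i$ is the $i$th coordinate function. If it does, we need the germ of $\Psi_i$. This germ is zero if $y_i\le1$. If $y_i>1$, the inactive factors equal $1$ near $y$. For an active factor with secret $\xi$, put $t=t_{ik}(y)$. The factor is $0$ near $y$ if $\xi>\lfloor t\rfloor$, and it is $1$ near $y$ if $\xi<\lfloor t\rfloor-1$. In the remaining cases the two tests reveal $\xi$.
\end{proof}

Now run any algorithm that makes at most $Q'$ queries to $H$. Let $Y_i$ be the number of {\it distinct} tests on level $i$, and let $X_i$ be the number of secrets of level $i$ that are found.

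\begin{lemma}[New tests require new secrets]\label{lem:count}
We have $Y_1\le2nQ'$, and $Y_{i+1}\le3nX_i$ for $1\le i<n$.
\end{lemma}

\begin{proof}
The first bound is clear. Let $y$ be a query that reaches level $i+1$. By Lemma~\ref{lem:hit}, one of its tests on level $i$ is answered with equality, and the cell of that secret contains $y_{>i}$. It is therefore enough to show that the queries with $y_{>i}$ in one fixed cell of level $i$ generate at most $3n$ distinct tests on level $i+1$.

Let $y,y'$ be two such queries, so that $\|y_{>i}-y'_{>i}\|<1/m_i$. Let grid $k$ be active at both on level $i+1$. Since $m_{i+1}/m_i=N^{-2}\le\frac1{4n}$, we have $c_{i+1,k}(y)=c_{i+1,k}(y')$, so the same secret is tested. By~\eqref{eq:tlip},
\[
|t_{i+1,k}(y)-t_{i+1,k}(y')|\le\frac{1+16n^2Nm_{i+1}}{m_i}\le\frac{17n^2}{N}\le1 .
\]
Hence $\lfloor t_{i+1,k}\rfloor$ takes at most two consecutive values on these queries. Each of the $n$ grids contributes at most three tests.
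\end{proof}

\begin{lemma}[New secrets require many tests]\label{lem:entropy}
For every $i$ we have $\nu\,\EE X_i\le\EE Y_i$.
\end{lemma}

\begin{proof}
Fix the random choices of the algorithm. By Lemma~\ref{lem:sim}, the whole run is an adaptive sequence of boundedly many tests. At any moment, the values of a secret $\xi$ that agree with the answers so far form an integer interval $I_\xi$. Given these answers, the secrets are independent and uniform on their intervals. Consider the potential
\[
\Phi_i=\sum_{\xi\text{ of level }i}\log_3\frac{N}{|I_\xi|},
\]
which has finitely many nonzero terms and starts at $0$. It is unchanged by repeated tests and by tests on other levels. A new test on level $i$ increases it by $-\log_3p$, where $p$ is the conditional probability of the answer received. There are at most three answers, so the conditional expectation of this increase is at most $1$. At the end of the run, therefore, $\EE\Phi_i\le\EE Y_i$. Every found secret contributes $\log_3N=\nu$, so $\Phi_i\ge\nu X_i$. Averaging over the random choices of the algorithm completes the proof.
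\end{proof}

\subsection{The lower bound}

\begin{theorem}[Exponential lower bound]\label{thm:lower}
Let $n\ge1$ and $b=\log_2(1/\eps)\ge10^4n^6$, and let $\Gamma$ be any product of closed intervals containing $[0,1]^n$. Consider a randomized algorithm with $Q$ queries, each of which returns the value and all derivatives of $G$. Suppose that it outputs an $\eps$-solution of {\rm(VIP)} with probability at least $1/2$ for every $C^\infty$ mapping $G$ satisfying {\rm(H$_1$)} and {\rm(H$_3$)}. Then
\[
Q\ge\left(\frac{b}{10^4n^6}\right)^{n}.
\]
\end{theorem}

\begin{proof}
Put $\theta=b/(10^4n^6)\ge1$ and $\nu=\lfloor20n\theta\rfloor\ge12n\theta$. Then $N=3^\nu\ge17n^2$. With $K=N^{4n}$ we have
\[
\log_2K^{64n^4}=256n^5\nu\log_23\le5120\,n^6\theta\log_23\le b .
\]
Let $H$ be the random cascade defined by~\eqref{eq:h}, and let $G$ be given by~\eqref{eq:G}. By Lemma~\ref{lem:adm} and Theorem~\ref{thm:transfer}, $G$ is always smooth and satisfies (H$_1$) and (H$_3$).

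Each query to $G$ at $u$ can be answered by one query to $H$ at $y(u)$. Add one more query at the output, so that $Q'=Q+1$. If the output is an $\eps$-solution, then this last query reaches level $n+1$ by Theorem~\ref{thm:transfer}, and $X_n\ge1$ by Lemma~\ref{lem:hit}. Applying Lemmas~\ref{lem:entropy} and~\ref{lem:count} alternately, we obtain
\[
\frac12\le\EE X_n\le\left(\frac{3n}{\nu}\right)^{n-1}\frac{2n(Q+1)}{\nu}\le\frac23\,(Q+1)\,(4\theta)^{-n}.
\]
Thus $Q\ge\frac34(4\theta)^n-1\ge\theta^n$.
\end{proof}

Theorems~\ref{thm:upper} and~\ref{thm:lower} together give the following.

\begin{corollary}[Oracle complexity of P-function VI's]\label{cor:tight}
Consider {\rm(VIP)} on $[0,1]^n$ under {\rm(H$_1$)} and either {\rm(H$_2$)} or {\rm(H$_3$)}. For deterministic and for randomized algorithms:
\begin{itemize}
\item[\rm(i)] for every fixed $n$, the oracle complexity is $\Theta(\log^n(1/\eps))$ as $\eps\to0$;
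\item[\rm(ii)] for $\log_2(1/\eps)=n^7$ and $n\to\infty$, it is $n^{\Theta(n)}$.
\end{itemize}
In particular, no algorithm solves {\rm(VIP)} for all $L$-Lipschitz uniform P-functions of modulus $\mu$ with a number of queries polynomial in $n$, $\log(L/\mu)$ and $\log(1/\eps)$.
\end{corollary}

\begin{remark}
For $\Gamma=\RR^n$, Theorem~\ref{thm:lower} says that inverting a smooth mapping whose Jacobians are all P-matrices, as in the Gale--Nikaido theorem, takes exponentially many evaluations. The hard instances also satisfy the global error bound of Proposition~\ref{prop:eb}. Uniqueness and such an error bound thus cannot replace the Minty condition in the polynomial-time result of~\cite{AFSZ}.
\end{remark}

\section{Hardness of (VIP) when the Mapping is Given by a Program}\label{sec:white}

The instances of Section~\ref{sec:lower} become easy once their secrets are disclosed. We now show that hardness persists, conditionally, when nothing about $G$ is hidden.

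\begin{definition}[Sink of Verifiable Line, cf.~\cite{BPR}]
An instance of (SVL) consists of $n$ and $\lambda$ in unary, a label $x_0\in\{1,\dots,2^\lambda\}$, and Boolean circuits $\mathsf{Suc}$ and $\mathsf{Ver}$. These define labels $x_{t+1}=\mathsf{Suc}(x_t,t)$ in the same range. It is promised that, for $0\le t<2^n$, $\mathsf{Ver}(x,t)$ accepts if and only if $x=x_t$. The task is to find $x_{2^n-1}$.
\end{definition}

Any other target time can be brought to this form by keeping the sequence constant after that time. The defining problem of PromiseUEOPL~\cite{FGMS} asks for the end of a single path with a known start. Vertices of the path can be recognized, and their successors and a strictly increasing nonnegative integer potential, zero at the start, can be computed. Letting $x_t$ be the last vertex of potential at most $t$ reduces this problem to (SVL). Moreover, Bitansky, Paneth and Rosen~\cite{BPR} proved that (SVL) has no polynomial-time algorithm if subexponentially secure indistinguishability obfuscation and injective one-way functions exist.

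\begin{theorem}[Hardness for explicit mappings]\label{thm:white}
From an instance of {\rm(SVL)} one can compute in polynomial time a rational $\eps$ and a program for a mapping $G:\RR^n\to\RR^n$ such that:
\begin{itemize}
\item[\rm(i)] $G$ is piecewise affine and satisfies {\rm(H$_1$)} and {\rm(H$_3$)};
\item[\rm(ii)] the program evaluates $G$ exactly at rational points in polynomial time;
\item[\rm(iii)] $x_{2^n-1}$ can be computed in polynomial time from any rational $\eps$-solution of {\rm(VIP)}.
\end{itemize}
Consequently, {\rm(VIP)} with a uniform P-function is PromiseUEOPL-hard, and it has no polynomial-time algorithm under the above cryptographic assumptions.
\end{theorem}

\begin{proof}
Each coordinate will store one checkpoint of the sequence. The schedule of checkpoints comes from Bennett's pebbling argument~\cite{B}, which is also used in~\cite{BPR,FGMS}. We proceed in three steps.

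{\it Step 1: Construct a cascade.}
For $z\in\RR^n$ put $\tau_n=0$, and for $i=n,\dots,1$ define
\[
a_i=8n\,x_{\tau_i+2^{i-1}},\qquad d_i=|z_i-a_i|,\qquad
\tau_{i-1}=\begin{cases}\tau_i+2^{i-1},&d_i\le2n,\\ \tau_i,&d_i>2n.\end{cases}
\]
In the first case we call coordinate $i$ {\it set}. Note that $\tau_i$ and $a_i$ depend only on $z_{>i}$. Let
\begin{equation}\label{eq:chi}
\chi_i(z)=\max\Bigl\{0,\ \min\Bigl\{1,\ \min_{l<i}\bigl(n+2-i-|z_l|\bigr),\ \min_{l>i}\bigl(|d_l-2n|-i\bigr)\Bigr\}\Bigr\},
\end{equation}
where an empty minimum is $+\infty$, and let $h_i(z)=z_i-a_i\chi_i(z)$. The product $a_i\chi_i$ does not depend on $z_i$.

Put $K=8n2^\lambda$, and take $z,z'$ with $\|z-z'\|\le1$. Suppose first that the same coordinates $l>i$ are set at both points. Then $a_i,\dots,a_n$ agree, and $|\chi_i(z)-\chi_i(z')|\le\|z-z'\|$. Otherwise let $l>i$ be the largest index at which they differ. Then $a_l$ is the same at both points, and $2n$ lies between the two values of $d_l$. So $|d_l-2n|\le1\le i$ at both points, and $\chi_i(z)=\chi_i(z')=0$. It follows that $a_i\chi_i$ is $K$-Lipschitz locally, hence globally. It is piecewise affine and takes values in $[0,K]$. Thus~\eqref{eq:cascade} defines a piecewise affine $K$-cascade $H$.

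Define $G$ by~\eqref{eq:G} and let $\eps=K^{-64n^4}$. All numbers involved have polynomially many bits, and (i) follows from Theorem~\ref{thm:transfer}. Below, $\tau_i,a_i,d_i$ are taken at $y$, and $\chi_i$ is taken at $(H_1(y),\dots,H_{i-1}(y),y_i,\dots,y_n)$.

{\it Step 2: Evaluate $H(y)$ in polynomial time.}
Make a first pass over $i=n,\dots,1$, keeping track of $\tau_i$ and $x_{\tau_i}$. Round $y_i/(8n)$ to a nearest integer $x$ and run $\mathsf{Ver}(x,\tau_i+2^{i-1})$, rejecting if $x$ is out of range. Acceptance gives $a_i$ and $d_i$. Rejection implies $d_i\ge4n$, so coordinate $i$ is not set. In both cases we obtain $\tau_{i-1}$ and $x_{\tau_{i-1}}$.

Make a second pass over $i=1,\dots,n$. We can compute $\chi_i$, because the terms $|d_l-2n|-i$ with $l$ rejected are at least $1$ and may be dropped from~\eqref{eq:chi}. This gives $H_i(y)$ unless $i$ was rejected and $\chi_i>0$. We claim that in this case every coordinate $j<i$ is set.

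Since $\chi_i>0$, we have $|H_l(y)|<n+2-i\le n$ for $l<i$, and $|d_l-2n|>i$ for $l>i$. We show that $d_j\le n$ by downward induction on $j<i$. The terms in $\chi_j$ satisfy
\[
\begin{array}{ll}
n+2-j-|H_l(y)|>i-j\ge1,&l<j,\\
|d_l-2n|-j\ge n-j\ge1,&j<l<i\ \mbox{(induction hypothesis)},\\
|d_l-2n|-j\ge2n-j\ge1,&l=i,\\
|d_l-2n|-j>i-j\ge1,&l>i .
\end{array}
\]
Hence $\chi_j=1$ and $d_j=|H_j(y)|\le n$, which proves the claim. It follows that $\tau_0=\tau_i+2^{i-1}-1$. Therefore $a_i=8n\,\mathsf{Suc}(x_{\tau_0},\tau_0)$, and $x_{\tau_0}$ is known from the first pass. This proves (ii).

{\it Step 3: Decode a solution.}
Let $u$ be an $\eps$-solution and $y=y(u)$. Then $\|H(y)\|\le1$ by Theorem~\ref{thm:transfer}. If $d_l\le1$ for all $l>i$, then every term in~\eqref{eq:chi} is at least $1$, so $\chi_i=1$ and $d_i=|H_i(y)|\le1$. By downward induction, $d_i\le1$ for all $i$. Thus $\tau_1+1=2^n-1$, and $x_{2^n-1}$ is the integer nearest to $y_1/(8n)$.
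\end{proof}

\begin{remark}[What remains open]
Our hard mappings are nonlinear, so the theorems do not settle the P-matrix linear complementarity problem. They do show that a polynomial algorithm for it must use more than evaluations, derivatives and the uniform P-property. Also, our instances have exponentially large $L/\mu$. We do not know whether a number of queries polynomial in $n$, $L/\mu$ and $\log(1/\eps)$ suffices for all Lipschitz uniform P-functions.
\end{remark}

\appendix
\section{Examples Comparing the Classes of Sections~\ref{sec:pre} and~\ref{sec:cascade}}\label{app}

\begin{example}[A cascade that is not a $\mathrm P_0$-function]\label{ex:cascade}
Let $H_1=y_1+2y_2$ and $H_2=y_2-H_1$. Then $H(y)=By$, and the matrices of Section~\ref{sec:cascade} are
\[
B=\begin{pmatrix}1&2\\-1&-1\end{pmatrix},\qquad A=\begin{pmatrix}R&R\\1&2\end{pmatrix}.
\]
Both leading minors of $B$ equal $1$, but $B_{22}<0$. The principal minors of $A^\top BA$ are $R^2+R-1$, $R^2+2R-4$ and $R^2$, which are positive for $R\ge2$.
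\end{example}

\begin{example}[The P-property and the Minty condition are independent]
A Minty solution is a point $u^*\in\Gamma$ with $\langle G(u),u-u^*\rangle\ge0$ for all $u\in\Gamma$; it always solves (VIP). On $[0,1]^2$, the mapping $G(u)=(u_1-3u_2,\,u_2)$ is a uniform P-function whose only solution is $0$. Since $\langle G(\one),\one\rangle=-1$, it has no Minty solution. On $[0,1]$, the mapping $G(u)=u(1-u)$ has the Minty solution $0$ but is not a $\mathrm P_0$-function.
\end{example}

\end{document}
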